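# Decoded Quantum Interferometry at twice the decoding radius in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decoded Quantum Interferometry (DQI), due to Jordan et al., approximates the Optimal Polynomial Intersection (OPI) problem by decoding a Reed–Solomon code in superposition. Rosmanis, and independently Khattar et al., implemented it in nearly linear time. Their algorithms stop at the unique-decoding radius. Recent list decoders reach twice that radius, but the exponent in their running time grows as they approach it.

We show that twice the radius can be approached in nearly linear time, on every input. In the setting of Rosmanis's theorem, this raises the fraction of satisfied constraints from $0.7179$ to $0.8-\varepsilon$. For sets of density one half and any rate above one half, the algorithm satisfies all constraints. The main ingredient is a nearly linear-time classical decoder that corrects independent errors in Reed–Solomon codes over prime fields up to the list-decoding capacity. The error values need not be uniformly distributed.

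## 1 Introduction

DQI [JSW+25] turns a decoder for a linear code into a quantum algorithm for an optimization problem. It descends from Regev's reduction and from the work of Yamakawa and Zhandry [YZ24]. The decoder determines both the speed of the algorithm and the quality of its output.

For OPI, these two goals have so far required different decoders. The nearly linear-time algorithms [Ros26, KSG+25] use unique decoding. The largest decoding radius is attained by list decoders whose running time is a polynomial of very large degree [BCP+26, Jer26]. This paper gives one decoder that serves both goals.

### 1.1 Decoded Quantum Interferometry

**The objective.** Let $p$ be a prime, let $B\in\mathbb F_p^{m\times n}$, and let $S_1,\dots,S_m\subset\mathbb F_p$ have size $r\approx\rho p$. We seek $x\in\mathbb F_p^n$ that maximizes
$$\mathrm{sat}(x):=|\{i:(Bx)_i\in S_i\}|.$$
DQI prepares a superposition of errors $y\in\mathbb F_p^m$ of Hamming weight about $\lambda m$ and computes the syndrome $B^\top y$. It erases $y$ by decoding $C^\perp:=\ker B^\top$, and then measures the syndrome in the Fourier basis.

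**The semicircle law.** If $\lambda m$ is below half the distance of $C^\perp$, the fraction of constraints that DQI satisfies tends to
$$
\mathrm{SCL}_\rho(\lambda):=\begin{cases}\big(\sqrt{\lambda(1-\rho)}+\sqrt{\rho(1-\lambda)}\big)^2&\text{if }\lambda\le1-\rho,\\ 1&\text{otherwise.}\end{cases}
$$
A larger $\lambda$ causes two difficulties. Decoding becomes harder, and distinct errors with the same syndrome interfere.

### 1.2 Optimal Polynomial Intersection

**The problem.** OPI is the case $B_{ij}=\alpha_i^j$ for $0\le j<n$, where $\alpha_1,\dots,\alpha_m\in\mathbb F_p$ are distinct. It asks for a polynomial of degree below $n$ whose value at $\alpha_i$ lies in $S_i$ for many $i$. The code $C^\perp$ has distance $n+1$, so at rate $n/m\approx R$ unique decoding gives $\mathrm{SCL}_\rho(R/2)$.

The main theorem of [Ros26] concerns $m=p-1$, $n=\lfloor p/10\rfloor+1$ and $r=\lfloor p/2\rfloor$. In time $O(p\operatorname{polylog}p)$ it attains the expected fraction
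$$\mathrm{SCL}_{1/2}(1/20)=\tfrac12+\tfrac{\sqrt{19}}{20}\approx0.7179.$$

**Our result.** We replace $R/2$ by $R$, in the same computational model.

**Theorem 1.1.** *Fix $R,\rho\in(0,1)$ and $\varepsilon>0$. Consider OPI instances with $m\to\infty$, $p\ge m$ prime, $n/m\to R$ and $r/p\to\rho$. The evaluation points and the sets of size $r$ are arbitrary. There is a quantum algorithm that, given $\mathrm{QRAM}_C$-access to the input, runs in time $O(m\operatorname{polylog}p)$ in the $\mathrm{QRAM}_Q$ model. For all large $m$, with probability at least $1-1/m$, it outputs a polynomial satisfying at least*
$$(\mathrm{SCL}_\rho(R)-\varepsilon)\,m$$
*constraints. If $R>1-\rho$, the polynomial satisfies all $m$ constraints.*

For the parameters of [Ros26], the fraction is $\mathrm{SCL}_{1/2}(1/10)-\varepsilon=0.8-\varepsilon$. The classical truncation heuristic gives $0.55$ [JSW+25].

The running time is optimal up to polylogarithmic factors, because the output has $\Theta(m)$ symbols. Only the constant factor depends on $\varepsilon$. That factor is enormous, so the result is purely asymptotic.

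**The decoder.** Theorem 1.1 rests on the following classical result.

**Theorem 1.2.** *Fix $\delta>0$. There is a randomized algorithm whose input is a prime $p\ge m$, distinct $\alpha_1,\dots,\alpha_m\in\mathbb F_p$, a number $\theta\le1$, an integer $1\le k\le(\theta-\delta)m$, and a word $w\in\mathbb F_p^m$. It always runs in time $O(m\operatorname{polylog}p)$ and outputs $O(1)$ polynomials.*

*Suppose that $f$ is a fixed polynomial of degree below $k$, and that $w_1,\dots,w_m$ are independent with*
$$\Pr[w_i=f(\alpha_i)]=\theta,\qquad \Pr[w_i=z]\le(1-\delta)\theta\quad\text{for all }z\ne f(\alpha_i).\tag{1}$$
*Then the output contains $f$ with probability $1-O(1/m)$.*

Condition (1) allows the errors to be concentrated on one or two values. We need this because the error distribution in DQI is the Fourier spectrum of $S_i$, which an adversary chooses.

The decoder interpolates twice. The first interpolation is that of [BCP+26], and it yields a differential equation for $f$. Solving this equation is the expensive step of the known algorithms, and we never solve it. We use it only to express high derivatives of $f$ through a bounded number of low ones.

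The second interpolation is done modulo these relations. We show that it produces a power of $Y-f(X)$. If it did not, its output would fit the received word noticeably better than it fits an independent copy of that word. This is unlikely, because the output almost never changes when one symbol is deleted.

### 1.3 Related work

**Beyond the semicircle law.** Chailloux and Tillich [CT25] and Chailloux [Cha25] used list decoders to improve on DQI for randomly shifted sets. Sun and Wootters [SW26a] showed that better solutions exist in the worst case at high rates. Horinaga and Yamakawa [HY26] and Jo [Jo26] gave polynomial-time worst-case algorithms at high rates. For $\rho=1/2$, the algorithm of [HY26] satisfies all constraints when $R>3/4$.

Brakensiek et al. [BCP+26] and Jeronimo [Jer26] then list decoded Reed–Solomon codes over prime fields up to capacity, which corresponds to $\lambda=R$. Sun and Wootters [SW26b] have since revisited worst-case OPI in light of these results. We have not checked their exact statements against ours. We therefore treat the value $\mathrm{SCL}_\rho(R)-\varepsilon$ in *polynomial* time, on all inputs, as prior art. We claim no priority for that value, or for the use of list recovery in Lemma 4.2. Our contribution is Theorem 1.2 and the running time that follows from it.

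**Fast decoding.** Nearly linear time was known up to the Johnson radius for Reed–Solomon codes [Ale05]. At $R=1/10$ and $\rho=1/2$, that radius corresponds to a fraction of about $0.7206$. Nearly linear time was also known up to capacity for folded Reed–Solomon and multiplicity codes [GHKS24]. We know of no earlier such decoder approaching capacity for ordinary Reed–Solomon codes, even for uniformly random errors. Enumerating lists is not a promising route, since they can be polynomially large below capacity [AGG26].

**Borrowed ideas.**

- The product state and its preparation come from [Ros26]. The same state appears in [Cha25].
- Polynomial growth of the algebra generated by the derivatives of a solution is classical. Related bounds are applied to Reed–Solomon codes in [HKS26, YuZ26].
- Leave-one-out stability is a standard tool in learning theory [BE02].
- The overlap argument for an imperfect decoder follows [CT25, HY26].
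- The Cauchy–Schwarz step in Appendix B is due to [BDIR21] and was brought to OPI in [SW26a].

**Organization.** Section 2 collects the tools. Section 3 describes the quantum algorithm and the decoder, with their running times. Section 4 proves the two theorems. Two lemmas are proved in the appendices.

## 2 Preliminaries

Throughout, $m$ is large, and hidden constants depend only on the parameters fixed in the theorem being proved. In particular, $p$ exceeds every constant that we introduce. *Nearly linear* means $O(m\operatorname{polylog}p)$.

### 2.1 Computational model

We use the model of [Ros26, Section 2.1]. The running time counts one- and two-qubit gates, coherent reads of the input ($\mathrm{QRAM}_C$), and coherent read-write accesses to the workspace ($\mathrm{QRAM}_Q$). Each set is stored as its indicator string. A classical random-access computation can be run reversibly in this model with polylogarithmic overhead, by recording its history and then uncomputing it.

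### 2.2 Fourier transform and polynomial arithmetic

Let $\omega:=e^{2\pi\mathrm i/p}$ and $F_p|u\rangle:=p^{-1/2}\sum_z\omega^{uz}|z\rangle$. This gate can be implemented to inverse-polynomial precision in time $\operatorname{polylog}p$. That precision suffices below, so we treat the gate as exact.

Write $K:=\mathbb F_p(X)$. Arithmetic on elements of $K$ of degree $O(m)$ takes nearly linear time. So do multipoint evaluation and Chinese remaindering in total degree $O(m)$ [GG13].

Given integer shifts $s_c\ge0$, the shifted degree of a polynomial vector $(q_c)_c$ is $\max_c(\deg q_c+s_c)$. A *reduced* basis of a module has the following property: for every $D$, each element of shifted degree below $D$ is an $\mathbb F_p[X]$-combination of basis vectors of shifted degree below $D$.

**Fact 2.1** ([ZLS12, ZL13, GSSV12]). *Consider a matrix over $\mathbb F_p[X]$ of constant dimensions and degree $O(m)$. In nearly linear time one can compute a basis of its kernel module. If it has full column rank, one can also compute a reduced basis of its row module, for any shifts of size $O(m)$. The outputs have degree $O(m)$.*

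### 2.3 Reed–Solomon codes

For OPI, put $k:=m-n$ and $v_i:=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}$. Then
$$C^\perp=\{(v_if(\alpha_i))_i:\deg f<k\}.$$
In nearly linear time one can compute the $v_i$, multiply by $B$ or $B^\top$, and find a solution of $B^\top y'=s$ [GG13, BLS03].

The following list-recovery bound is used only in the analysis.

**Fact 2.2** ([Jer26, Theorem 1.1]). *Fix $\delta>0$ and $L\ge1$. Let $p\ge m$ be prime, let $1\le k\le(1-\delta)m$, and let $H_1,\dots,H_m\subset\mathbb F_p$ have size at most $L$. At most $m^{O(1)}$ polynomials $f$ of degree below $k$ satisfy $f(\alpha_i)\in H_i$ for at least $k+\delta m$ indices $i$.*

### 2.4 Hidden derivatives

Fix constants $d$ and $M$. For $Q\in K[Y_0,\dots,Y_d]$, let
$$Q[f]:=Q(f,f',\dots,f^{(d)})\in K.$$
The *$Y$-degree* of $Q$ is its total degree in the $Y_j$. For $Q\in\mathbb F_p[X,Y_0,\dots,Y_d]$, the weighted degree $\operatorname{wdeg}Q$ gives weight $1$ to $X$ and weight $k$ to each $Y_j$. Thus $\deg Q[f]\le\operatorname{wdeg}Q$ whenever $\deg f<k$.

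For $\alpha,z\in\mathbb F_p$, put $T:=X-\alpha$ and
$$E_{\alpha,z}:=\sum_{j=0}^d\frac{(-T)^j}{j!}\,Y_j-z.$$
Let $\mathcal I_{\alpha,z}$ be the ideal of $\mathbb F_p[X,Y_0,\dots,Y_d]$ generated by all $T^aE_{\alpha,z}^b$ with $a+(d+1)b\ge M$. If $f(\alpha)=z$, then Taylor's formula shows that $T^{d+1}$ divides $E_{\alpha,z}[f]$. Hence
$$f(\alpha)=z\ \text{ and }\ Q\in\mathcal I_{\alpha,z}\quad\Longrightarrow\quad(X-\alpha)^M\mid Q[f].\tag{2}$$

The next lemma is the interpolation step of [BCP+26, Jer26]. Appendix A proves the form that we need.

**Lemma 2.3.** *For every $\delta\in(0,1)$ there are constants $d,M$ with the following property. For all $1\le k\le m$ and $w\in\mathbb F_p^m$, the ideal $\bigcap_i\mathcal I_{\alpha_i,w_i}$ contains a nonzero $Q$ with $Y$-degree at most $2M$ and $\operatorname{wdeg}Q<M(k+\delta m)$.*

## 3 Algorithm

Choose a rational $\lambda_0\in(0,R)$ with $\mathrm{SCL}_\rho(\lambda_0)\ge\mathrm{SCL}_\rho(R)-\varepsilon/2$. If $R>1-\rho$, also require $\lambda_0>1-\rho$. Set
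$$\gamma:=\frac{R-\lambda_0}4,\qquad\lambda:=\min\Big\{\lambda_0,\,1-\frac rp\Big\},\qquad\ell:=\lfloor n-2\gamma m\rfloor,\qquad\tau:=\mathrm{SCL}_{r/p}(\lambda).$$
For large $m$ we have $\lambda m\le n-3\gamma m$, and $\lambda$ is bounded away from $0$ and $1$. Moreover $\tau\to\mathrm{SCL}_\rho(\lambda_0)$, and $\tau=1$ exactly if $R>1-\rho$.

When $\tau<1$, call $x$ *good* if $\mathrm{sat}(x)\ge(\tau-\varepsilon/3)m$. When $\tau=1$, call it good if $\mathrm{sat}(x)=m$. It suffices to find a good $x$.

### 3.1 Stages One to Three: a product state

Let $|S_i\rangle$ and $|\overline S_i\rangle$ be the uniform superpositions over $S_i$ and its complement. Define
$$|\widehat G_i\rangle:=F_p\big(\sqrt{1-r/p}\,|S_i\rangle-\sqrt{r/p}\,|\overline S_i\rangle\big),\qquad|\varphi_i\rangle:=\sqrt{1-\lambda}\,|0\rangle+\sqrt\lambda\,|\widehat G_i\rangle.$$
Note that $\langle0|\widehat G_i\rangle=0$, and that measuring $F_p^{-1}|\varphi_i\rangle$ gives an element of $S_i$ with probability $\tau$.

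The construction in [Ros26, Sections 3.2–3.4] prepares
$$|\varphi\rangle:=\bigotimes_i|\varphi_i\rangle=\sum_y\varphi(y)|y\rangle$$
in nearly linear time. It applies to any $\lambda$, which enters only as a rotation angle.

Under the distribution $|\varphi(y)|^2$, the coordinates of $y$ are independent and each is zero with probability $1-\lambda$. By Hoeffding's inequality,
$$\Pr[\,|y|>\ell\,]\le e^{-\Omega(m)}.\tag{3}$$

**Claim 3.1.** *For $z\ne0$ we have $|\varphi_i(z)|^2\le(1-\Omega(1))(1-\lambda)$.*

*Proof.* Let $\sigma:=\sum_{u\in S_i}\omega^{uz}$. Since $\lambda/(1-\lambda)\le(p-r)/r$,
$$|\varphi_i(z)|^2=\frac{\lambda|\sigma|^2}{r(p-r)}\le(1-\lambda)\frac{|\sigma|^2}{r^2}.$$
The terms of $\sigma$ are distinct $p$-th roots of unity. At most $r/2+1$ of them lie within angle $\pi r/(2p)$ of any given direction. Therefore $|\sigma|\le\frac r2\big(1+\cos\frac{\pi r}{2p}\big)+1$. ∎

### 3.2 Stage Four: erasing the error

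**The syndrome decoder.** Given a syndrome $s$, the randomized procedure $\mathrm{Dec}$ does the following.

1. Solve $B^\top y'=s$ and add a uniformly random word of $C^\perp$ to $y'$.
2. Apply Theorem 1.2 to $w_i:=y_i'/v_i$ with $\theta:=1-\lambda$, and pick one output $g$ at random.
3. Return $y'-(v_ig(\alpha_i))_i$ if its weight is at most $\ell$. In all other cases, return $0$.

Suppose that $y$ is drawn from $|\varphi(y)|^2$ and $s=B^\top y$. Then $y'-y=(v_if(\alpha_i))_i$ for a uniformly random $f$ that is independent of $y$, and $w_i=f(\alpha_i)+y_i/v_i$.

We have $k\le(\theta-3\gamma)m$, and Claim 3.1 gives (1) for a constant $\delta>0$. By Theorem 1.2 and (3), there is a constant $c_0>0$ such that
$$\Pr[\mathrm{Dec}(B^\top y)=y]\ge c_0.\tag{4}$$

**One run of the quantum algorithm.**

1. Sample the coins of $\mathrm{Dec}$ classically, so that it becomes a function.
2. Prepare $|\varphi\rangle$ and map $|y\rangle|0\rangle$ to $|y-\mathrm{Dec}(B^\top y)\rangle|B^\top y\rangle$.
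3. Measure the first register, and abort unless it is zero.
4. Apply $(F_p^{-1})^{\otimes n}$ to the second register and measure it, obtaining $x$.
5. Compute $\mathrm{sat}(x)$ with $m$ input queries, and accept if $x$ is good.

A run takes nearly linear time. Section 4.2 shows that it accepts with probability $\Omega(1)$. The algorithm makes $O(\log m)$ runs and outputs an accepted $x$.

### 3.3 The decoder

We now describe the algorithm of Theorem 1.2. It has two subroutines.

**Closure.** Fix $d$, $M$ and the word $w$. Let $\mathcal P_j$ be the $\mathbb F_p[X]$-module of polynomials in $\mathbb F_p[X,Y_0,\dots,Y_d]$ of $Y$-degree at most $j$. The module $\mathcal P:=\mathcal P_{2M}$ is free of constant rank, and we write $K\mathcal P$ for its $K$-span. Put
$$\Lambda:=\mathcal P\cap\bigcap_{i=1}^m\mathcal I_{\alpha_i,w_i}.$$

Call a $K$-subspace $U\subseteq K\mathcal P$ *$D$-closed* if it contains every $Q\in\Lambda+(U\cap\mathcal P)$ with $\operatorname{wdeg}Q<D$. An intersection of $D$-closed subspaces is $D$-closed. Let $\mathrm{cl}_D(U_0)$ be the smallest one that contains $U_0$.

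Define $\mathrm{cl}^{-i}_D(U_0)$ in the same way, but with the $i$-th ideal omitted from $\Lambda$. This operation does not use $w_i$.

**Claim 3.2.**

(a) *If $D=O(m)$ and $U_0$ is given by a basis of $X$-degree $O(m)$, then such a basis of $\mathrm{cl}_D(U_0)$ can be computed in nearly linear time.*

(b) *Suppose that $\deg f<k$ and that $f(\alpha_i)=w_i$ for at least $D/M$ indices. If $Q[f]=0$ for all $Q\in U_0$, then the same holds for all $Q\in\mathrm{cl}_D(U_0)$.*

(c) *For fixed $w$ and $U_0$, all but $O(1)$ integers $D$ satisfy $\mathrm{cl}_D^{-i}(U_0)=\mathrm{cl}_D(U_0)$ for every $i$.*

*Proof.* (a) Let $q$ be the coefficient vector of $Q\in\mathcal P$. Expand $Q$ in the variables $T,E_{\alpha_i,w_i},Y_1,\dots,Y_d$. Membership in $\mathcal I_{\alpha_i,w_i}$ then takes the form $qA_i\equiv0\pmod{(X-\alpha_i)^M}$, for an explicit matrix $A_i$ of constant size.

Chinese remaindering combines these conditions into $qA\equiv0\pmod h$, where $h=\prod_i(X-\alpha_i)^M$. So $\Lambda$ is a projection of the left kernel of the matrix formed by stacking $A$ on $hI$. Similarly, $U\cap\mathcal P$ is obtained from a basis of $U$ by taking a kernel twice.

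Start with $U=U_0$. Compute a reduced basis of $\Lambda+(U\cap\mathcal P)$ with respect to $\operatorname{wdeg}$, and add to $U$ the basis vectors of weighted degree below $D$. Repeat until $U$ stops growing, which takes $O(1)$ rounds. Every added vector lies in $\mathrm{cl}_D(U_0)$, and the final space is $D$-closed. Fact 2.1 bounds the cost.

(b) It suffices to show that $U=\{Q:Q[f]=0\}$ is $D$-closed. If $Q\in\Lambda+(U\cap\mathcal P)$, then by (2) the polynomial $Q[f]$ has at least $D$ roots, counted with multiplicity. If also $\operatorname{wdeg}Q<D$, then $Q[f]=0$.

(c) We claim that
$$\mathrm{cl}_D(U_0)\subseteq\mathrm{cl}_D^{-i}(U_0)\subseteq\mathrm{cl}_{D+M}(U_0).$$
The first inclusion holds because omitting an ideal enlarges $\Lambda$. The second holds because multiplication by $(X-\alpha_i)^M$ restores the omitted condition, raises the weighted degree by $M$, and is invertible over $K$.

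The space $\mathrm{cl}_D(U_0)$ increases with $D$ and has bounded dimension. Hence the two outer spaces differ for only $O(1)$ values of $D$. ∎

**Relations among higher derivatives.** We use the closure with two parameter pairs, $(d_1,M_1)$ and $(d_2,M_2)$, where $d_2=M_2-1$.

Let $P\in\mathbb F_p[X,Y_0,\dots,Y_{d_1}]$ have $Y$-degree between $1$ and $2M_1$. Let $Y_h$ be the last variable that occurs in $P$, and set
$$G:=\frac{\partial P}{\partial Y_h}\ne0,\qquad H:=\frac{\partial P}{\partial X}+\sum_{j<h}Y_{j+1}\frac{\partial P}{\partial Y_j}.$$
Define a derivation $\mathcal D$ on $\mathbb F_p[X,Y_0,\dots,Y_h,1/G]$ by
$$\mathcal DX=1,\qquad\mathcal DY_j=Y_{j+1}\ \ (j<h),\qquad\mathcal DY_h=-H/G.$$
Let $\pi_P:K[Y_0,\dots,Y_{d_2}]\to K(Y_0,\dots,Y_h)$ be the $K$-algebra map that sends $Y_j$ to $\mathcal D^jY_0$. Let $Z(P)$ be the space of elements of $\ker\pi_P$ of $Y$-degree at most $2M_2$.

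**Claim 3.3.**

(a) *If $P[f]=0$ and $G[f]\ne0$, then $Q[f]=0$ for all $Q\in Z(P)$.*

(b) *The image under $\pi_P$ of the polynomials of $Y$-degree at most $M_2$ has $K$-dimension at most $(4M_1M_2^2+1)^{d_1+1}$.*

(c) *If $P$ has $X$-degree $O(m)$, then a basis of $Z(P)$ of $X$-degree $O(m)$ can be computed in nearly linear time.*

*Proof.* (a) Differentiating $P[f]=0$ gives $f^{(h+1)}=-H[f]/G[f]$. Evaluation at $f$ therefore turns $\mathcal D$ into $d/dX$. It follows that $\pi_P(Q)[f]=Q[f]$.

(b) We have $\mathcal D^jY_0=L_j/G^{2j}$, where $L_0=Y_0$ and
$$L_{j+1}=G\cdot(G\,\mathcal DL_j)-2jL_j\cdot(G\,\mathcal DG).$$
The operator $G\mathcal D$ maps polynomials to polynomials and raises the $Y$-degree by at most $2M_1$. So $L_j$ has $Y$-degree at most $1+4jM_1$.

Over the common denominator $G^{2d_2M_2}$, every element of the image therefore has a numerator of $Y$-degree at most $M_2(1+4d_2M_1)\le4M_1M_2^2$. These numerators involve at most $d_1+1$ of the variables $Y_j$.

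(c) After clearing denominators, $Z(P)$ is the kernel of a matrix of constant size and degree $O(m)$. Apply Fact 2.1. ∎

**The algorithm of Theorem 1.2.** By decreasing $\delta$, we may assume that $1/\delta$ is an integer and at least $2$. Put $\zeta:=\delta^2/8$. Let $(d_1,M_1)$ be given by Lemma 2.3 for $\delta/2$. Choose a multiple $M_2$ of $1/\zeta$ so large that
$$2\,(4M_1M_2^2+1)^{d_1+1}\le(1+\zeta)^{\zeta M_2}.\tag{5}$$
This is possible because the left side is polynomial in $M_2$ and the right side is exponential.

1. For $a=1,2$, independently choose a uniformly random integer $D_a\in[(\theta-2\zeta)M_am,\ (\theta-\zeta)M_am]$.
2. Compute $U_1:=\mathrm{cl}_{D_1}(0)$ with parameters $(d_1,M_1)$. It is nonzero by Lemma 2.3. Let $P_0$ be the first row of its reduced echelon form over $K$, multiplied by the monic least common denominator. Thus $P_0$ depends only on $U_1$.
3. While $P_s$ involves some $Y_j$, let $P_{s+1}$ be its derivative with respect to the last such variable. Compute $U_{2,s}:=\mathrm{cl}_{D_2}(Z(P_s))$ with parameters $(d_2,M_2)$.
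4. For each $s$ with $U_{2,s}\cap K[Y_0]\ne0$, compute the monic greatest common divisor in $K[Y_0]$ of this space. If it equals $(Y_0-g)^e$ for some $e\ge1$ and some polynomial $g$ of degree below $k$, output $g$.

There are at most $2M_1$ values of $s$. In Step 4, the candidate $g$ is read off from the coefficient $-eg$ of $Y_0^{e-1}$. Apart from the two subroutines, the algorithm performs $O(1)$ operations on elements of $K$ of degree $O(m)$. Its running time is therefore nearly linear on every input.

## 4 Performance analysis

### 4.1 Success probability of the decoder

Fix $f$ as in Theorem 1.2. We work with the second parameter pair and write
$$M:=M_2,\qquad t:=\delta M,\qquad M':=M-t,\qquad J:=\zeta M.$$
These are integers, and $M'\ge M/2$. Since $d_2+1=M$, the ideal $\mathcal I_{\alpha,z}$ is generated by $T^M$ and $E_{\alpha,z}$. If $z=f(\alpha)$, then $Y_0-f$ is congruent to a multiple of $T$ modulo $E_{\alpha,z}$. Hence
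$$(Y_0-f)^t\,T^{M'}\in\mathcal I_{\alpha,f(\alpha)}.\tag{6}$$

For a subspace $U\subseteq K\mathcal P$, define
$$U':=\{Q\in K\mathcal P_J:(Y_0-f)^tQ\in U\}.$$
Call $U$ *bad* if $(Y_0-f)^t\notin U$ and $U'$ has codimension at most $\frac12(1+\zeta)^J$ in $K\mathcal P_J$. This notion does not involve the received word. The next lemma says that a bad subspace can be closed only for an atypical word.

**Lemma 4.1.** *To every bad $U$ one can assign functions $s_1^U,\dots,s_m^U:\mathbb F_p\to[0,2]$ with the following properties.*

(a) *With $U$ held fixed and $w$ distributed as in (1),*
$$\sum_i\mathbb E\,s_i^U(w_i)\le\big((1-\delta)\theta+4\zeta\big)m.$$

(b) *If $U$ is $D$-closed for a word $w$ and an integer $D\ge(\theta-2\zeta)Mm$, then*
$$\sum_is_i^U(w_i)\ge\big((1-\delta)\theta+5\zeta\big)m.$$

*Proof.* **A degree at which growth is slow.** For $0\le j\le J$, the module $\mathcal P_j/(\mathcal P_j\cap U')$ is finitely generated and torsion-free over $\mathbb F_p[X]$, hence free. Let $\nu_j$ be its rank. Since $U$ is bad,
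$$1=\nu_0\le\nu_1\le\dots\le\nu_J\le\tfrac12(1+\zeta)^J.$$

Write $T_i:=X-\alpha_i$, and let $N_{i,j}$ be the image of $\mathcal P_j$ in
$$\mathcal P_J\big/\big(T_i^M\mathcal P_J+(U'\cap\mathcal P_J)\big).$$
The module $N_{i,j}$ is generated by $\nu_j$ elements and annihilated by $T_i^M$. So $\dim N_{i,j}\le M\nu_j$. In this proof, $\dim$ always means dimension over $\mathbb F_p$.

Consider
$$\Psi_j:=Mm\nu_j+\sum_i\dim N_{i,j}\le2Mm\nu_j.$$
We have $\Psi_0\ge Mm$ and $\Psi_J\le(1+\zeta)^JMm$. Hence some $j<J$ satisfies $\Psi_{j+1}\le(1+\zeta)\Psi_j$. Fix the least such $j$, and put $\Delta_i:=\dim N_{i,j+1}-\dim N_{i,j}$. Every term of $\Psi_j$ is nondecreasing in $j$, so
$$\nu_{j+1}\le2\nu_j,\qquad\sum_i\Delta_i\le2\zeta Mm\nu_j.\tag{7}$$

**The functions $s_i^U$.** Let $C_i(z)$ be the quotient of $N_{i,j+1}$ by the image of $E_{\alpha_i,z}\mathcal P_j$. Let
$$\kappa_i(z):=\dim\big(C_i(z)/T_i^{M'}C_i(z)\big)\le M'\nu_{j+1}.$$
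The module $C_i(z)$ is a direct sum of modules $\mathbb F_p[X]/(T_i^a)$ with $a\le M$. For each of these, $a\le(M/M')\min\{a,M'\}$. Therefore
$$\dim C_i(z)\le\frac M{M'}\,\kappa_i(z).\tag{8}$$
Define
$$s_i^U(z):=\begin{cases}\kappa_i(z)/(M\nu_j)&\text{if }z=f(\alpha_i),\\ \kappa_i(z)/(M'\nu_j)&\text{otherwise.}\end{cases}$$
By (7), these values lie in $[0,2]$.

**Proof of (a).** Fix $i$. Let $V:=N_{i,j+1}/T_i^{M'}N_{i,j+1}$, and let $V_0\subseteq V$ be the image of $\mathcal P_j$. Then
$$\dim V_0\le M'\nu_j,\qquad\dim V-\dim V_0\le\Delta_i.$$

Choose an $\mathbb F_p$-linear right inverse of the map $\mathcal P_j\to V_0$, and an $\mathbb F_p$-linear projection of $V$ onto $V_0$. Let $\Theta:V_0\to V_0$ be the operator that lifts a vector to $\mathcal P_j$, multiplies it by $E_{\alpha_i,0}$, maps the result to $V$, and projects it to $V_0$.

Since $E_{\alpha_i,z}=E_{\alpha_i,0}-z$, the image of $E_{\alpha_i,z}\mathcal P_j$ in $V$ has dimension at least $\operatorname{rank}(\Theta-z)$. The codimension of that image is $\kappa_i(z)$. Thus
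$$\kappa_i(z)\le\Delta_i+\dim\ker(\Theta-z).$$
Eigenspaces for distinct eigenvalues are independent, so
$$\sum_z\dim\ker(\Theta-z)\le M'\nu_j.$$

By (1) and the identity $M'=(1-\delta)M$, each $\kappa_i(z)$ enters $\mathbb E\,s_i^U(w_i)$ with coefficient at most $\theta/(M\nu_j)$. The coefficients sum to at most $1/(M'\nu_j)$. Hence
$$\mathbb E\,s_i^U(w_i)\le\frac{\Delta_i}{M'\nu_j}+(1-\delta)\theta.$$
Summing over $i$, and using (7) and $M'\ge M/2$, proves (a).

**Proof of (b).** Choose $\nu_j$ monomials in $Y_0,\dots,Y_{d_2}$ of degree at most $j$ that are $K$-independent modulo $U'$. Consider their combinations $Q$ with coefficients in $\mathbb F_p[X]$ of degree below $D-(t+J)k$. These form an $\mathbb F_p$-space that meets $U'$ only in $0$. Its dimension is
$$\nu_j\big(D-(t+J)k\big)\ge M\nu_j\big(\theta-2\zeta-\delta(\theta-\delta)-\zeta\big)m=M\nu_j\big((1-\delta)\theta+5\zeta\big)m.$$

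Impose the following conditions on $Q$.

- If $w_i\ne f(\alpha_i)$, require the image of $Q$ in $C_i(w_i)$ to vanish.
- If $w_i=f(\alpha_i)$, require the image of $Q$ in $C_i(w_i)/T_i^{M'}C_i(w_i)$ to vanish.

By (8), there are at most $M\nu_j\sum_is_i^U(w_i)$ linear conditions. If (b) fails, some nonzero $Q$ satisfies them all. For each $i$ we then have
$$Q\in T_i^{a_i}\mathcal P_J+E_{\alpha_i,w_i}\mathcal P_j+(U'\cap\mathcal P_J),$$
where $a_i=M'$ if $w_i=f(\alpha_i)$, and $a_i=M$ otherwise.

Put $\widetilde Q:=(Y_0-f)^tQ$. It lies in $\mathcal P$ and has weighted degree below $D$. By (6), for each $i$ there is $u_i\in U\cap\mathcal P$ with $\widetilde Q-u_i\in\mathcal I_{\alpha_i,w_i}$.

By the Chinese remainder theorem, some $\mathbb F_p[X]$-combination $u$ of the $u_i$ satisfies $u\equiv u_i\pmod{T_i^M}$ for all $i$. Then $\widetilde Q-u\in\Lambda$. Since $U$ is $D$-closed, $\widetilde Q\in U$. This means that $Q\in U'$, a contradiction. ∎

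*Proof of Theorem 1.2.* Let $s$ be the least index with $P_s[f]=0$ and $P_{s+1}[f]\ne0$, and put $\mathbf U:=U_{2,s}$. If there is no such index, $\mathbf U$ is undefined.

**It suffices that $\mathbf U$ is not bad.** By Hoeffding's inequality, $f$ agrees with $w$ in at least $(\theta-\zeta)m$ places, except with probability $e^{-\Omega(m)}$. Assume that it does.

Then $P_0[f]=0$ by Claim 3.2(b). The sequence $P_0,P_1,\dots$ ends in a nonzero element of $\mathbb F_p[X]$, so $s$ exists. By Claims 3.3(a) and 3.2(b), every element of $\mathbf U$ vanishes at $f$.

Because $\ker\pi_{P_s}$ is an ideal, $\mathbf U'$ contains all of its elements of $Y$-degree at most $J$. By Claim 3.3(b) and (5), the codimension of $\mathbf U'$ is at most $\frac12(1+\zeta)^J$. So if $\mathbf U$ is not bad, it contains $(Y_0-f)^t$. The greatest common divisor in Step 4 then divides $(Y_0-f)^t$ and vanishes at $f$, and the algorithm outputs $f$.

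**Leaving one symbol out.** We now drop the assumption on the number of agreements and bound $\Pr[\mathbf U\text{ is bad}]$.

Define $\mathbf U^{-i}$ as we defined $\mathbf U$, but with $\mathrm{cl}^{-i}$ in Steps 2 and 3. Then $\mathbf U^{-i}$ is independent of $w_i$. Each of $D_1,D_2$ is uniform on $\Omega(m)$ values. Apply Claim 3.2(c) first to $D_1$, and then to $D_2$ with $D_1$ fixed. With two undefined values counted as equal, this gives
$$\Pr[\mathbf U^{-i}\ne\mathbf U\text{ for some }i]=O(1/m).\tag{9}$$

For a bad $U$, define the centered function
$$\tilde s_i^U(z):=s_i^U(z)-\sum_{z'}\Pr[w_i=z']\,s_i^U(z').$$
If $U$ is not bad or is undefined, put $\tilde s_i^U:=0$. Then $|\tilde s_i^U|\le2$, and independence gives $\mathbb E\,\tilde s_i^{\mathbf U^{-i}}(w_i)=0$.

The space $\mathbf U$ is $D_2$-closed for $w$. So whenever it is bad, Lemma 4.1 gives $\sum_i\tilde s_i^{\mathbf U}(w_i)\ge\zeta m$. Using (9), we obtain
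$$\zeta m\Pr[\mathbf U\text{ is bad}]\le\sum_i\mathbb E\,\tilde s_i^{\mathbf U}(w_i)\le\sum_i\mathbb E\,\tilde s_i^{\mathbf U^{-i}}(w_i)+4m\cdot O(1/m)=O(1).$$
Hence $\mathbf U$ is bad with probability $O(1/m)$. ∎

### 4.2 Number of satisfied constraints

We return to the parameters chosen at the start of Section 3. The following lemma, proved in Appendix B, controls the interference between errors with the same syndrome.

**Lemma 4.2.** *For every choice of the sets $S_i$,*
$$\Gamma:=\sum_{\substack{y\ne y',\ B^\top y=B^\top y'\\|y|,\,|y'|\le n-\gamma m}}|\varphi(y)|\,|\varphi(y')|\le e^{-\Omega(m)}.$$

*Proof of Theorem 1.1.* Define the linear map $A|y\rangle:=(F_p^{-1})^{\otimes n}|B^\top y\rangle$. Call a vector $\psi$ *$C$-dominated* if it is supported on weights at most $n-\gamma m$ and $|\psi(y)|\le C|\varphi(y)|$ for all $y$. Any two $C$-dominated vectors satisfy
$$|\langle A\psi,A\psi'\rangle-\langle\psi,\psi'\rangle|\le C^2\Gamma.\tag{10}$$

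**The truncated state is concentrated on good outputs.** Let $\Phi$ be multiplication by $\mathrm{sat}(x)$. On the error register, let $\widetilde\Phi:=\sum_i\Pi_i$, where $\Pi_i$ acts on the $i$-th qudit as $F_p\big(\sum_{u\in S_i}|u\rangle\langle u|\big)F_p^{-1}$. The identity
$$(A\psi)(x)=p^{(m-n)/2}\big((F_p^{-1})^{\otimes m}\psi\big)(Bx)$$
shows that $\Phi A=A\widetilde\Phi$.

Let $\varphi_\le$ be the restriction of $\varphi$ to weights at most $\ell$, and put $\psi:=(\widetilde\Phi-\tau m)\varphi_\le$. In the state $\varphi$, the observable $\widetilde\Phi$ has the binomial distribution with parameters $m$ and $\tau$. Together with (3), this gives
$$\|\psi\|\le\sqrt{\tau(1-\tau)m}+e^{-\Omega(m)}.$$

Next we check that $\psi$ is $O(m)$-dominated. For $\mu\in\{0,1\}^m$, let $|\mathcal E_\mu\rangle$ be the product state with $|\widehat G_i\rangle$ where $\mu_i=1$ and $|0\rangle$ elsewhere. These states have disjoint supports, and
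$$|\varphi\rangle=\sum_\mu c_\mu|\mathcal E_\mu\rangle,\qquad c_\mu:=\lambda^{|\mu|/2}(1-\lambda)^{(m-|\mu|)/2}.$$
The projector $\Pi_i$ preserves the span of $|0\rangle$ and $|\widehat G_i\rangle$. Flipping one bit of $\mu$ changes $c_\mu$ by a bounded factor. So the coefficient of $|\mathcal E_\mu\rangle$ in $\Pi_i\varphi_\le$ is $O(c_\mu)$, and it vanishes if $|\mu|>\ell+1$. Summing over $i$ proves the domination.

By (10) and Lemma 4.2,
$$\|(\Phi-\tau m)A\varphi_\le\|=\|A\psi\|\le\sqrt{\tau(1-\tau)m}+e^{-\Omega(m)}.$$
If $x$ is not good, then $|\mathrm{sat}(x)-\tau m|$ is at least $\varepsilon m/3$ when $\tau<1$, and at least $1$ when $\tau=1$. Let $\Pi$ be the projector onto the good $x$. In both cases,
$$\|(I-\Pi)A\varphi_\le\|=o(1).\tag{11}$$

**The algorithm's state overlaps the truncated state.** Fix the coins of $\mathrm{Dec}$. Let $\varphi_*$ be the restriction of $\varphi$ to the errors $y$ with $\mathrm{Dec}(B^\top y)=y$. The run accepts with probability $\|\Pi A\varphi_*\|^2$.

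These errors have weight at most $\ell$ and distinct syndromes, so $\|A\varphi_*\|=\|\varphi_*\|\le1$. Both $\varphi_*$ and $\varphi_\le$ are $1$-dominated. By (10) and (11),
$$\|\varphi_*\|^2-\Gamma\le|\langle A\varphi_\le,A\varphi_*\rangle|\le\sqrt{1+\Gamma}\;\|\Pi A\varphi_*\|+o(1),$$
uniformly in the coins.

By (4), the average of $\|\varphi_*\|^2$ over the coins is at least $c_0$. By Jensen's inequality, a run accepts with probability at least $c_0^2-o(1)$. Hence $O(\log m)$ runs find a good $x$ with probability at least $1-1/m$. ∎

### 4.3 Optimality of the radius

No classical decoder, however slow, can handle the state $|\varphi\rangle$ on all inputs for a constant $\lambda>R$.

To see this, let every $S_i$ be the set of nonzero squares. The Gauss sum bound gives $|\varphi_i(z)|^2\le2/p$ for $z\ne0$, so $|\varphi(y)|^2\le(2/p)^{|y|}$. For fixed coins, a decoder is correct on at most $p^n$ errors. Its success probability is therefore at most
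$$\Pr\big[\,|y|<(R+\lambda)m/2\,\big]+p^n(2/p)^{(R+\lambda)m/2}\le e^{-\Omega(m)}.$$
Exceeding $\mathrm{SCL}_{1/2}(R)$ on all inputs by this route would thus require a different state or a quantum decoder.

## Appendix A. Proof of Lemma 2.3

We compare the numbers of unknowns and equations, following [BCP+26]. Put
$$\beta:=1+\delta/2,\qquad H_d:=\sum_{j=1}^d\frac1j,\qquad\xi:=\frac{\beta(d+1)}{H_d}.$$
Since $\beta>1$, we can fix $d$ so large that
$$\frac{(ed)^{1/\beta}}{d+1}<\frac12\Big(\frac\delta8\Big)^3.\tag{12}$$

Let $\mathcal N(W)$ be the set of $c\in\mathbb Z_{\ge0}^d$ with $\sum_jjc_j\le W$, and write $|c|:=\sum_jc_j$. Keep $d$ fixed and let $M\to\infty$. The points of $\mathcal N(\xi M)$, divided by $M$, equidistribute in the simplex $\{x\ge0:\sum_jjx_j\le\xi\}$. The $j$-th coordinate of its centroid is $\xi/(j(d+1))$. Hence the average of $|c|$ over $\mathcal N(\xi M)$ is $(\beta+o(1))M$. Comparing volumes also gives
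$$\frac{|\mathcal N(\xi M+M)|}{|\mathcal N(\xi M)|}\to(1+1/\xi)^d\le e^{H_d/\beta}\le(ed)^{1/\beta}.\tag{13}$$

**Unknowns.** Let $Q$ range over the span of the monomials $X^uY_0^{c_0}Y_1^{c_1}\cdots Y_d^{c_d}$ with
$$c=(c_1,\dots,c_d)\in\mathcal N(\xi M),\qquad|c|\le(1+3\delta/4)M,\qquad c_0\le\delta M/8,\qquad u<\delta Mm/8.$$
These have $Y$-degree at most $2M$. Since $k\le m$, their weighted degree is below $M(k+\delta m)$.

By Markov's inequality, at least a fraction $\delta/7-o(1)$ of $\mathcal N(\xi M)$ satisfies the bound on $|c|$. So for large $M$ the number of unknowns is at least
$$(\delta/8)^3M^2m\,|\mathcal N(\xi M)|.$$

**Equations.** For each $i$, substitute $X=\alpha_i+T$ and
$$Y_0=w_i+E-\sum_{j=1}^d\frac{(-T)^j}{j!}\,Y_j.$$
Membership in $\mathcal I_{\alpha_i,w_i}$ means that the coefficient of $T^aE^bY_1^{c_1'}\cdots Y_d^{c_d'}$ vanishes whenever $a+(d+1)b<M$.

Each factor $Y_j$ created by the substitution comes with a factor $T^j$. So only $c'\in\mathcal N(\xi M+M)$ can occur in these terms. The total number of equations is therefore at most
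$$m\,M\Big\lceil\frac M{d+1}\Big\rceil\,|\mathcal N(\xi M+M)|.$$
By (12) and (13), this is smaller than the number of unknowns once $M$ is a large enough constant. A nonzero solution exists. ∎

## Appendix B. Proof of Lemma 4.2

Write $b_i(z):=|\varphi_i(z)|$. Then $\sum_zb_i(z)^2=1$, $b_i(0)^2=1-\lambda$ and $b_i(-z)=b_i(z)$. Put
$$\eta:=16^{-2/\gamma},\qquad H_i:=\{0\}\cup\{z:b_i(z)>\eta\}.$$
Each $H_i$ has at most $1+\eta^{-2}$ elements.

Call a nonzero $c\in C^\perp$ *heavy* if $c_i\in H_i$ for at least $k+\gamma m/2$ indices, and *light* otherwise. We split $\Gamma$ according to the type of $c=y-y'$.

**Heavy differences.** By Fact 2.2, applied to the sets $H_i/v_i$, there are $m^{O(1)}$ heavy words. Each contributes at most
$$\prod_i\sum_zb_i(z)\,b_i(z-c_i).$$
Every factor is at most $1$.

Suppose that $c_i\ne0$, and let $q:=\lceil4/(1-\lambda)\rceil<p$. The elements $c_i,2c_i,\dots,qc_i$ are distinct. So $b_i(jc_i)\le1/\sqrt q\le b_i(0)/2$ for some $1\le j\le q$. Applying Cauchy–Schwarz along $0,c_i,\dots,jc_i$ gives
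$$\sum_zb_i(z)b_i(z-c_i)=1-\frac12\sum_z\big(b_i(z)-b_i(z-c_i)\big)^2\le1-\frac{1-\lambda}{8q}.$$
Every nonzero codeword has more than $n$ nonzero coordinates. The heavy words therefore contribute $e^{-\Omega(m)}$ in total.

**Light differences.** Fix the supports $Z$ and $Z'$ of $y$ and $y'$, and put $u:=|Z\cup Z'|$. We may assume $u>n$, since otherwise no nonzero codeword is supported in $Z\cup Z'$.

For fixed $c$, summing over the coordinates in $Z\cap Z'$ produces factors that are at most $1$. The contribution of $(Z,Z',c)$ is thus at most
$$\prod_{i\in Z\triangle Z'}b_i(c_i).$$

A light $c$ has more than $n-\gamma m/2$ coordinates with $c_i\notin H_i$. All of them lie in $Z\cup Z'$, and at most $n-\gamma m$ lie in $Z\cap Z'$. So there is a set $I_0\subseteq Z\triangle Z'$ of size $\lceil\gamma m/2\rceil$ on which $b_i(c_i)\le\eta$. Fix $I_0$ as well. We have
$$|Z\triangle Z'|=2u-|Z|-|Z'|\ge2(u-n)+2\gamma m.$$
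Hence $(Z\triangle Z')\setminus I_0$ contains disjoint sets $I_1$ and $I_2$, each of size $u-n$.

A codeword supported in $Z\cup Z'$ is determined by its restriction to $I_1$. Indeed, two such words with the same restriction differ in at most $n$ places. The same holds for $I_2$. By Cauchy–Schwarz, the words $c$ associated with $(Z,Z',I_0)$ contribute at most
$$\eta^{|I_0|}\Big(\sum_c\prod_{i\in I_1}b_i(c_i)^2\Big)^{1/2}\Big(\sum_c\prod_{i\in I_2}b_i(c_i)^2\Big)^{1/2}\le\eta^{|I_0|}\le16^{-m}.$$

There are at most $8^m$ triples $(Z,Z',I_0)$, so the light words contribute at most $2^{-m}$. Adding the two contributions gives $\Gamma\le e^{-\Omega(m)}$. ∎
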